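\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\kX}{k[\![X]\!]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\proj}{proj}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
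\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[defi]{Remark}
\newtheorem*{setup}{Set-up}

\title[Lifts of periodic algebras and contraction algebras]{Lifts of periodic algebras and semisimple deformations of contraction algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a self-injective algebra whose simple modules have period dividing four. We show that all orders in separable algebras which reduce to $A$ have the same decomposition matrix, whatever their base rings. In characteristic zero we construct such an order for every finite-dimensional Jacobi algebra of a symmetric quiver. It follows that the contraction algebra of a smooth threefold flop deforms to exactly one semisimple algebra. This was conjectured by Wemyss, and was known in types $A$ and $D$. By lifting silting complexes to these orders we also show that the Jacobi algebras in question are silting-discrete, and that the decomposition matrix determines their two-term silting complexes.
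\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{contraction algebra} of a flopping curve in a smooth complex threefold was defined by Donovan and Wemyss \cite{DW} as the base of the universal noncommutative deformation of the curve. Toda \cite{Toda} showed that its dimension is $\sum_j j^2n_j$, where the $n_j$ are the \emph{Gopakumar--Vafa invariants} of the curve. Hua and Toda \cite{HT} accounted for the squares: when the threefold is deformed generically, the contraction algebra deforms to $\prod_j M_j(\C)^{n_j}$. Wemyss conjectured that it deforms to no other semisimple algebra (see \cite{JS}). One could then read off the $n_j$ from any semisimple deformation, whether or not it has a geometric origin. Jelisiejew and Smoktunowicz \cite{JS} proved the conjecture in types $A$ and $D$, and deformations of certain algebras of type $E$ are computed in \cite{SS}. Here we prove it in all types.

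Our setting resembles that of Eisele \cite{Eisele}, who compares two finite-dimensional algebras by realising both as reductions of one order, and moving silting complexes up to the order and down again. We also pass between an order and its reduction, but with one algebra and two orders:
\[
K\otimes_R\Gamma\ \hookleftarrow\ \Gamma\ \twoheadrightarrow\ A\ \twoheadleftarrow\ \Gamma'\ \hookrightarrow\ K'\otimes_{R'}\Gamma'.
\]
The task is to find a structure on $A$ which, like a silting complex, passes to \emph{every} order reducing to $A$, and which is rich enough to determine the outer terms. For contraction algebras periodicity is such a structure. The fourth syzygy of the bimodule $A$ is invertible, and this persists in any lift $\Gamma$. We deduce that the schemes of right ideals of $\Gamma$ carry virtual point counts which are the same on the special and on the generic fibre. On the special fibre they depend only on $A$. On the generic fibre they recover the Wedderburn decomposition.

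Let $k$ be an algebraically closed field. We say that a $k$-algebra $A$ \emph{deforms to} a semisimple $k$-algebra $S$ if there is a $\kX$-order which reduces to $A$ and becomes isomorphic to $S$ over the algebraic closure of $k(\!(X)\!)$. A flat family over a smooth curve or a disc with special fibre $A$ and general fibre $S$ gives such an order by completion.

\begin{mainthm}[Wemyss's conjecture]\label{thmA}
The contraction algebra of a flopping contraction of a smooth complex threefold, of any Dynkin type and with any number of exceptional curves, deforms to exactly one semisimple algebra. If the exceptional curve is irreducible, then this algebra is $\prod_j M_j(\C)^{n_j}$, where the $n_j$ are the Gopakumar--Vafa invariants.
\end{mainthm}

Apart from the last sentence this has little to do with threefolds. We say that an algebra has \emph{period four} if it is self-injective and $\Omega^4S\cong S$ in the stable category for each simple module $S$. A \emph{separable lift} of $A$ is an order in a separable algebra, over a complete discrete valuation ring with residue field $k$, which reduces to $A$.

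\begin{mainthm}[Uniqueness]\label{thmB}
Let $A$ be a basic $k$-algebra of period four, where $k$ has arbitrary characteristic. Then any two separable lifts of $A$ have the same decomposition matrix, up to the order of its rows. The two base rings may differ, and may be of equal or of mixed characteristic.
\end{mainthm}

Theorem~\ref{thm product} expresses this matrix in terms of $A$. Periodicity cannot be dropped. In characteristic two the symmetric algebra $k[x,y]/(x^2,y^2)$ deforms to $k^4$ by putting $x^2=Xx$ and $y^2=Xy$, and to $M_2(k)$ by putting $xy+yx=X$.

A quiver is \emph{symmetric} if it has as many arrows from $i$ to $j$ as from $j$ to $i$, for all vertices $i$ and $j$. Every quiver with one vertex is symmetric.

\begin{mainthm}[Existence]\label{thmC}
Assume $\operatorname{char}(k)=0$. Let $A$ be the completed Jacobi algebra of a potential on a symmetric quiver, and assume $\dim_kA<\infty$. Then $A$ is weakly symmetric of period four and has a separable lift over $\kX$. In particular, $A$ deforms to exactly one semisimple algebra.
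\end{mainthm}

Brown and Wemyss \cite{BW} conjecture that such algebras come from flops, but we do not assume this. Once a lift is available, silting complexes can be moved to it as in \cite{Eisele}, and from there to the generic fibre. This has the following consequence.

\begin{mainthm}[Silting complexes]\label{thmD}
Let $A$ be a basic weakly symmetric $k$-algebra of period four which has a separable lift. Then the cones of the basic two-term silting complexes over $A$ are exactly the chambers of the arrangement of hyperplanes $\beta^\perp$, where $\beta$ runs over the rows of the decomposition matrix. Moreover, $A$ is silting-discrete.
\end{mainthm}

\subsection*{Relation to other work}
Hua and Toda \cite{HT} already use Donaldson--Thomas counts of ideals to recover the $n_j$ from a contraction algebra, and the product in Theorem~\ref{thm product} has the same shape as theirs. Their deformation comes from the threefold. The new step is Proposition~\ref{prop bundle}, which provides an obstruction theory in the sense of \cite{BF} over an arbitrary lift, using neither a threefold nor a potential. Davison \cite{Davison} studied the corresponding invariants of finite-dimensional Jacobi algebras. For contraction algebras the description of silting complexes by a hyperplane arrangement is due to August \cite{August}. The two-term silting complexes over algebras of quaternion type were determined in \cite{EJR}.

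\subsection*{Conventions}
Throughout, $k$ is algebraically closed and $A$ is a basic finite-dimensional $k$-algebra, with a full set of orthogonal primitive idempotents $e_1,\ldots,e_r$ and simple modules $S_1,\ldots,S_r$. We use right modules and compose paths from left to right. By $R$ we denote a complete discrete valuation ring with residue field $k=R/\pi R$ and field of fractions $K$. An \emph{$R$-order} is an $R$-algebra which is free of finite rank over $R$. We write $(-)^\vee$ for linear duals, and $|d|=\sum_id_i$ for $d\in\Z_{\geq0}^r$.

\section{Preliminaries}

\subsection{Lifts}\label{subsec lifts}
\begin{defi}
A \emph{lift} of $A$ is an $R$-order $\Gamma$ together with an isomorphism $\Gamma/\pi\Gamma\cong A$. We lift the $e_i$ to orthogonal idempotents of $\Gamma$ and keep their names. The lift is \emph{separable} if $\bar K\otimes_R\Gamma$ is semisimple. In that case $n_\beta(\Gamma)$, for $\beta\in\Z_{\geq0}^r$, denotes the number of isomorphism classes of simple $\bar K\otimes_R\Gamma$-modules $V$ with $\dim Ve_i=\beta_i$ for all $i$.
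\end{defi}

The decomposition matrix has $n_\beta(\Gamma)$ rows equal to $\beta$, and
\begin{equation}\label{eqn wedderburn}
\bar K\otimes_R\Gamma\cong\prod_\beta M_{|\beta|}(\bar K)^{n_\beta(\Gamma)}.
\end{equation}
Replacing $R$ by its integral closure in a finite extension of $K$ changes neither $A$ nor the $n_\beta(\Gamma)$. When studying a given separable lift we will therefore assume that $K\Gamma=K\otimes_R\Gamma$ is split.

If an idempotent $e\in\Gamma$ is central modulo $\pi$, then $e\Gamma(1-e)$ and $(1-e)\Gamma e$ vanish by Nakayama's lemma. Lifts can thus be treated block by block. A simple projective module over a basic self-injective algebra belongs to a block isomorphic to $k$, whose only lift is $R$.

\subsection{Silting complexes}
A complex $T\in\mathcal K^b(\proj\Lambda)$ over a ring $\Lambda$ is \emph{pre-silting} if $\Hom(T,T[i])=0$ for $i>0$, and \emph{silting} if it also generates $\mathcal K^b(\proj\Lambda)$ as a thick subcategory. A silting complex is \emph{tilting} if the vanishing holds for all $i\neq0$. \emph{Two-term} means concentrated in degrees $-1$ and $0$.

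\begin{prop}[{\cite[Proposition 3.1, Theorem 3.3]{Rickard}, \cite[Proposition 6.1]{Eisele}}]\label{prop lift silting}
Let $\Gamma$ be a lift of $A$. Every pre-silting complex $\bar T$ over $A$ is the reduction of a pre-silting complex $T$ over $\Gamma$, which is unique up to isomorphism. If $\bar T$ is tilting, then so is $T$, and $\End(T)$ is an $R$-order which reduces to $\End(\bar T)$.\qed
\end{prop}

\begin{prop}[{\cite[Propositions 2.4 and 2.5, Corollary 3.8, Theorems 5.1 and 5.5]{AIR}}]\label{prop air}\leavevmode
\begin{enumerate}
\item\label{air1} Let $P'\to P\to M\to0$ be a minimal projective presentation over $A$. If $\Hom_A(P,M)\to\Hom_A(P',M)$ is surjective, then $P$ and $P'$ have no common non-zero summand.
\item\label{air2} A two-term pre-silting complex over $A$ is determined by its class in $K_0(\proj A)$.
\item\label{air3} The classes of the indecomposable summands of a basic two-term silting complex form a basis of $K_0(\proj A)$. If one summand is removed, then the rest has exactly two completions to a basic two-term silting complex.\qed
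\end{enumerate}
\end{prop}

\subsection{Conservation of number}
We write $c$ for total Chern classes and $s$ for Segre classes, as in \cite{Fulton}. The next lemma is the deformation invariance of virtual classes (cf.\ \cite[\S7]{BF}). We include the standard argument because our base is a discrete valuation ring. The parts of \cite{Fulton} that we use hold over such a base by \cite[\S20.1]{Fulton}.

\begin{lemma}\label{lemma conservation}
Let $N$ be a smooth $R$-scheme of finite type and relative dimension $n$. Let $Z\subseteq N$ be a closed subscheme which is projective over $R$, with ideal sheaf $\cI$. Assume that $\cI/\cI^2$ is a quotient of a locally free $\mathcal O_Z$-module $\cE$ of rank $n$. Then the integer
\[
\int_{Z_L}c(\cE^\vee)\cap s(Z_L,N_L)
\]
is the same for $L=k$ and $L=K$.
\end{lemma}
\begin{proof}
Let $C$ be the normal cone of $Z$ in $N$, and $C(L)$ that of $Z_L$ in $N_L$. They are closed subschemes of the vector bundle $E=\Spec\operatorname{Sym}\cE$. By \cite[Example 4.1.8]{Fulton} the integer in question is the degree of the zero-cycle class on $Z_L$ whose pull-back to $E_L$ is $[C(L)]$. Specialisation commutes with flat pull-back and proper push-forward \cite[\S20.3]{Fulton}. So it suffices to show that $[C(K)]$ specialises to the class of $[C(k)]$.

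On $D=\Spec\bigoplus_{m\in\Z}\cI^mu^{-m}$, where $\cI^m=\mathcal O_N$ for $m\leq0$, both $u$ and $\pi$ define principal Cartier divisors. The cycle of $u$ is $[C]$. The cycle of $\pi$ is $[D']+\alpha$, where $D'$ is the analogue of $D$ for $Z_k\subseteq N_k$, and $\alpha$ is supported on $u=0$. Intersection with a principal divisor annihilates cycles supported on it. Hence intersecting $[C]$ with $\pi$ gives the specialisation of $[C(K)]$, and intersecting $[D']+\alpha$ with $u$ gives $[C(k)]$. The two classes agree on $C_k\subseteq E_k$ by \cite[Theorem 2.4]{Fulton}.
\end{proof}

\section{Lifts for algebras of period four}

In this section we prove Theorem~\ref{thmB}. By \S\ref{subsec lifts} we may ignore simple projective modules.

\begin{setup}
Let $A$ have period four and no simple projective modules. Let $Q$ be its Gabriel quiver, and fix a surjection $kQ\to A$ with admissible kernel. Let $\Gamma$ be any lift of $A$. Lifting the arrows gives a surjection $RQ\to\Gamma$, whose kernel we call $I$. Let
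\begin{equation}\label{eqn resolution}
0\longrightarrow\Omega\longrightarrow P_3\xrightarrow{\ d_3\ }P_2\longrightarrow P_1\longrightarrow P_0\longrightarrow\Gamma\longrightarrow0
\end{equation}
be the beginning of a minimal projective resolution of $\Gamma$ over $\Gamma^{\rm op}\otimes_R\Gamma$. We indicate reduction modulo $\pi$ by a bar.
\end{setup}

The sequence \eqref{eqn resolution} splits on either side, and it reduces to the minimal bimodule resolution of $A$. By \cite[1.5]{Happel} the bimodule $\Gamma e_i\otimes_Re_j\Gamma$ therefore occurs $\dim_k\Ext^n_A(S_i,S_j)$ times in $P_n$, and $S_i\otimes_\Gamma P_\bullet$ is the beginning of a minimal projective resolution of $S_i$ over $A$. The map
\[
P_1=\bigoplus_{a:\,i\to j}\Gamma e_i\otimes_Re_j\Gamma\longrightarrow\bigoplus_i\Gamma e_i\otimes_Re_i\Gamma=P_0
\]
is obtained from the standard bimodule resolution of $RQ$ by tensoring with $\Gamma$ on both sides. Its kernel is thus $\Tor_1^{RQ}(\Gamma,\Gamma)=I/I^2$, and so
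\begin{equation}\label{eqn conormal}
\Coker(d_3)\cong I/I^2.
\end{equation}

\subsection{Lifting the period}
Over a field the first part of the next lemma is due to Green, Snashall and Solberg \cite{GSS}.

\begin{lemma}\label{lemma period}\leavevmode
\begin{enumerate}
\item There are an automorphism $\sigma$ of $\Gamma$ fixing all $e_i$, and a free generator $\omega$ of $\Omega$ as a left module, such that $\omega a=\sigma(a)\omega$ for all $a\in\Gamma$.
\item\label{period2} If $K\Gamma$ is split semisimple, then $K\otimes_R(P_0\oplus P_2)\cong K\otimes_R(P_1\oplus P_3)$ as bimodules.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $S_i\otimes_\Gamma\Omega\cong\Omega^4S_i\cong S_i$, so $\Omega/\rad(\Gamma)\Omega\cong\Gamma/\rad(\Gamma)$ as bimodules. Choose a preimage $\omega\in\bigoplus_ie_i\Omega e_i$ of $1$. As $\Omega$ is projective on the left, it is free on $\omega$. This defines an $R$-algebra endomorphism $\sigma$ which fixes the $e_i$. The right $A$-module $\bar\Omega$ is projective and has every $S_i$ as a quotient, so it is faithful. Hence $\bar\sigma$ is injective, and $\sigma$ is an automorphism.

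For the second part let $V$ be a simple $K\Gamma$-module. Then $V^\sigma=V\otimes_\Gamma\Omega$ is simple and has the same dimension vector. For any simple $V'$ the functor $V\otimes_\Gamma-\otimes_\Gamma V'^\vee$ is exact, and \eqref{eqn resolution} gives
\[
\sum_{n=0}^3(-1)^n\dim_KV\otimes_\Gamma P_n\otimes_\Gamma V'^\vee=\delta_{V,V'}-\delta_{V^\sigma,V'}.
\]
The left hand side depends only on dimension vectors. Comparing $V'=V$ with $V'=V^\sigma$ shows that $V^\sigma\cong V$. So $\sigma$ is inner on $K\Gamma$ by the Skolem--Noether theorem, that is, $K\otimes_R\Omega\cong K\Gamma$. The claim follows because all $K\Gamma$-bimodules are semisimple.
\end{proof}

For a bimodule $P$ let $P^*$ be the set of bimodule maps $P\to\Gamma\otimes_R\Gamma$, where the target carries the outer action. It is again a bimodule: if $\theta(p)=\sum u\otimes v$, then $(a\theta b)(p)=\sum ub\otimes av$. We use the same notation over $A$. Let $M$ be a $\Gamma$-module which is locally free of finite rank over some commutative $R$-algebra. Each $\theta\in P^*$ induces a map from $M\otimes_\Gamma P\otimes_\Gamma M^\vee$ to the linear endomorphisms of $M$, namely
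\[
\theta_M(x\otimes p\otimes\xi)(y)=\sum\xi(yv)\,xu.
\]
Directly from the definitions,
\begin{equation}\label{eqn theta}
(a\theta b)_M(w)(y)=\theta_M(w)(ya)\cdot b.
\end{equation}

\begin{lemma}\label{lemma theta}
There is a $\theta\in P_3^*$ with the following property. If $M=mA$ is a cyclic $A$-module, then the map
\[
M\otimes_\Gamma P_3\otimes_\Gamma M^\vee\longrightarrow(M\otimes_\Gamma P_2\otimes_\Gamma M^\vee)\oplus M:\quad w\mapsto\big(d_3w,\ \theta_M(w)(m)\big)
\]
is injective.
\end{lemma}
\begin{proof}
The algebra $A$ is Frobenius. On $A$-bimodules $(-)^*$ is therefore exact, and agrees with the $k$-dual up to twisting the two actions by automorphisms. Hence $\Theta=\Coker(\bar P_2^*\to\bar P_3^*)$ is isomorphic to $\bar\Omega^*$. By Lemma~\ref{lemma period} this is $A$ with its actions twisted by automorphisms. So there is a $\theta\in P_3^*$ whose image in $\Theta$ satisfies $\Theta=A\theta=\theta A$.

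Let $w$ be in the kernel of the map in the statement. Since $d_3w=0$, the endomorphism $\theta'_M(w)$ depends only on the image of $\theta'\in\bar P_3^*$ in $\Theta$. For $a\in A$ choose $b$ with $a\theta=\theta b$ in $\Theta$. Then \eqref{eqn theta} gives $\theta_M(w)(ma)=\theta_M(w)(m)\cdot b=0$. Hence $\theta_M(w)=0$, and by \eqref{eqn theta} again $\theta'_M(w)=0$ for all $\theta'$. As $\bar P_3$ is a summand of a free bimodule, this forces $w=0$.
\end{proof}

\subsection{Schemes of right ideals}
Fix $d\in\Z_{\geq0}^r$. Let $N_d$ be the $R$-scheme of quotient modules of $RQ$ which are locally free with dimension vector $d$. This is the noncommutative Hilbert scheme (see \cite{ER}). Consider the affine space of pairs consisting of a representation of $Q$ of dimension vector $d$ and an element $m$ of it. The pairs for which $m$ is a generator form an open subscheme, and this is a Zariski locally trivial principal $\prod_i\mathrm{GL}_{d_i}$-bundle over $N_d$. It is trivial wherever the images of $m$ under a fixed set of paths form a basis. In particular $N_d$ is smooth over $R$. We write $\cM$ for the universal quotient and $m$ for its generator.

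Let $Z_d\subseteq N_d$ be the closed subscheme on which $I$ annihilates $\cM$. Its ideal sheaf $\cI$ is generated by the matrix coefficients of the elements of $I$. It parametrises quotient modules of $\Gamma$, so it is closed in a Grassmannian and projective over $R$. On $Z_d$ we have the vector bundles
\begin{equation}\label{eqn Pn}
\cP_n=\cM\otimes_\Gamma P_n\otimes_\Gamma\cM^\vee\cong\bigoplus_{i,j}\big(\cM e_i\otimes(\cM e_j)^\vee\big)^{\oplus\dim\Ext_A^n(S_i,S_j)}\qquad(0\leq n\leq3).
\end{equation}
The description of $N_d$ as a quotient gives the class of its relative tangent bundle in the Grothendieck group of vector bundles on $Z_d$:
\begin{equation}\label{eqn tangent}
[T_{N_d}]=[\cP_1^\vee]+[\cM]-[\cP_0^\vee].
\end{equation}

\begin{prop}\label{prop bundle}
The sheaf $\cI/\cI^2$ is a quotient of a vector bundle $\cE$ on $Z_d$ with
\[
[\cE]=[\cP_2]+[\cM]-[\cP_3].
\]
\end{prop}
\begin{proof}
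The rule $x\otimes f\otimes\xi\mapsto\xi(xf)$ defines a surjection $\cM\otimes_\Gamma I/I^2\otimes_\Gamma\cM^\vee\to\cI/\cI^2$. Here $x$ and $\xi$ are extended locally to $N_d$, and the choice of extensions only matters modulo $\cI^2$. By \eqref{eqn conormal} the source is $\Coker(\cP_3\to\cP_2)$.

Now consider $\psi:\cP_3\to\cP_2\oplus\cM$ given by $w\mapsto(d_3w,\theta_\cM(w)(m))$, with $\theta$ as in Lemma~\ref{lemma theta}. Since $Z_d$ is projective over $R$, its closed points are cyclic $A$-modules. By that lemma $\psi$ is injective on the fibre at each of them, so $\cE=\Coker(\psi)$ is locally free. Projection onto $\cP_2$ maps $\cE$ onto $\Coker(\cP_3\to\cP_2)$.
\end{proof}

Set $\chi(d)=\sum_{n=0}^3(-1)^n\rank\cP_n$. By \eqref{eqn tangent} this is the rank of $\cE$ minus the relative dimension of $N_d$.

\begin{defi}
If $\chi(d)\neq0$, set $v_d(A)=0$. Otherwise set
\[
v_d(A)=\int_{Z_{d,k}}\frac{c(\cP_2^\vee)\,c(\cM^\vee)}{c(\cP_3^\vee)}\cap s(Z_{d,k},N_{d,k}).
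\]
\end{defi}

The special fibres $Z_{d,k}\subseteq N_{d,k}$ are defined by the surjection $kQ\to A$ alone. In view of \eqref{eqn Pn}, the numbers $v_d(A)$ do not depend on $R$ or $\Gamma$.

\begin{thm}[Product formula]\label{thm product}
If $\Gamma$ is a separable lift of $A$, then
\[
\sum_dv_d(A)\,q^d=\prod_\beta\Big(1-(-1)^{|\beta|}q^\beta\Big)^{|\beta|\,n_\beta(\Gamma)}\qquad\text{in }\Z[q_1,\ldots,q_r].
\]
\end{thm}
\begin{proof}
We may assume that $K\Gamma$ is split. Let $V_1,\ldots,V_s$ be its simple modules, with dimension vectors $\beta_l$ and dimensions $b_l=|\beta_l|$. The quotients of $K\Gamma=\bigoplus_lV_l^\vee\otimes V_l$ are the modules $\bigoplus_lU_l\otimes V_l$, where $U_l$ is a quotient space of $V_l^\vee$. By Morita equivalence the same holds in families. Thus $Z_{d,K}$ is the disjoint union of the varieties
\[
G=\prod_l\operatorname{Gr}(i_l,b_l),\qquad\text{where }\sum_li_l\beta_l=d.
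\]
On $G$ we have $\cM=\bigoplus_l\cU_l^{\oplus b_l}$, where the $\cU_l$ are the tautological quotient bundles. Therefore
\[
[T_G]=[\cM]-\sum_l[\cU_l^\vee\otimes\cU_l],\qquad\text{and so}\qquad[T_G]-[T_G^\vee]=[\cM]-[\cM^\vee].
\]
Lemma~\ref{lemma period}\,\eqref{period2} shows that $\cP_0\oplus\cP_2\cong\cP_1\oplus\cP_3$ on $G$. In particular $Z_{d,K}$ is empty unless $\chi(d)=0$. If $\mathcal N$ is the normal bundle of $G$ in $N_{d,K}$, then \eqref{eqn tangent} and Proposition~\ref{prop bundle} give
\[
[\cE^\vee]-[\mathcal N]=[\cE^\vee]-[T_{N_d}]+[T_G]=[\cM^\vee]-[\cM]+[T_G]=[T_G^\vee].
\]
Since $s(G,N_{d,K})=c(\mathcal N)^{-1}\cap[G]$, we obtain
\[
\int_Gc(\cE^\vee)\cap s(G,N_{d,K})=\int_Gc(T_G^\vee)=\prod_l(-1)^{i_l(b_l-i_l)}\binom{b_l}{i_l}.
\]
If $\chi(d)=0$, then Lemma~\ref{lemma conservation} applies by Proposition~\ref{prop bundle}, and $v_d(A)$ is the sum of these numbers over all $G$. If $\chi(d)\neq0$ the same is true, since the sum is empty. Finally $i(b-i)\equiv i(b-1)$ modulo $2$, so summing over $d$ yields $\prod_l(1+(-1)^{b_l-1}q^{\beta_l})^{b_l}$.
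\end{proof}

The coefficient of $q^\beta$ in this product is $\pm|\beta|\,n_\beta(\Gamma)$ plus an expression in the $n_\gamma(\Gamma)$ with $|\gamma|<|\beta|$. By induction the $v_d(A)$ determine all $n_\beta(\Gamma)$. This proves Theorem~\ref{thmB}. The following will be needed in \S\ref{sec silting}.

\begin{corollary}\label{cor simple roots}
Assume in addition that $A$ is weakly symmetric, and let $\Gamma$ be a separable lift. Then $n_d(\Gamma)>0$ whenever $d$ is the dimension vector of a simple $A$-module $S$.
\end{corollary}
\begin{proof}
The sequence $0\to S\to S\otimes_\Gamma P_3\to S\otimes_\Gamma P_2$ begins a minimal injective resolution of $S$, and the injective hull of $S$ is its projective cover. Hence $\dim\Ext^{3-n}_A(S,S)=\dim\Ext^n_A(S,S)$ for $n=0,1$, and $\chi(d)=0$. The scheme $Z_{d,k}$ has a single point, so $v_d(A)$ is the multiplicity of $N_{d,k}$ along $Z_{d,k}$, which is positive. By Theorem~\ref{thm product} it equals $n_d(\Gamma)$.
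\end{proof}

\section{Lifts for Jacobi algebras}

We now turn to existence. The lift will come from a generic perturbation of the potential, in analogy with the Morsification of an isolated critical point.

\begin{setup}
Let $Q$ be a finite symmetric quiver, and let $W\in\widehat{kQ}$ be a possibly infinite linear combination of cycles of length at least two. Let $\bar I$ be the closure of the ideal generated by the cyclic derivatives $\partial_aW$ for $a\in Q_1$. Assume that $A=\widehat{kQ}/\bar I$ has finite dimension $n$.
\end{setup}

Recall the standard complex of projective $A$-bimodules (see \cite{Ginzburg,HI})
\begin{equation}\label{eqn cotangent}
C_3\xrightarrow{\ d_3\ }C_2\xrightarrow{\ d_2\ }C_1\longrightarrow C_0\longrightarrow A\longrightarrow0,
\end{equation}
where
\[
C_0=C_3=\bigoplus_iAe_i\otimes e_iA,\qquad C_1=\bigoplus_{a:\,i\to j}Ae_i\otimes e_jA,\qquad C_2=\bigoplus_{a:\,i\to j}Ae_j\otimes e_iA.
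\]
The map $d_2$ sends the generator $\varrho_a$ belonging to $a$ to the image of $\partial_aW$ under the universal derivation $\widehat{kQ}\to C_1$. The map $d_3$ sends the $i$-th generator to $e_i\sum_a(a\varrho_a-\varrho_aa)e_i$. The complex is exact at $C_1$, $C_0$ and $A$, and it is self-dual: $C_\bullet^*\cong C_{3-\bullet}$.

The following is probably known to experts. For one vertex compare \cite{HK}, and for the exactness statement \cite{HI}.

\begin{prop}\label{prop jacobi period}
The algebra $A$ is weakly symmetric of period four, and \eqref{eqn cotangent} is exact at $C_2$.
\end{prop}
\begin{proof}
For finite-dimensional modules set $[M,N]=\dim\Hom_A(M,N)-\dim\Ext^1_A(M,N)$. The complex $\Hom_A(M\otimes_AC_\bullet,N)$ has cohomology $\Hom_A(M,N)$ and $\Ext_A^1(M,N)$ in degrees $0$ and $1$. By self-duality it has cohomology $\Ext^1_A(N,M)^\vee$ and $\Hom_A(N,M)^\vee$ in degrees $2$ and $3$. Its Euler characteristic is zero because $Q$ is symmetric. Hence $[M,N]=[N,M]$.

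Let $M$ be the injective hull of $S_i$, with minimal projective presentation $P'\to P\to M\to0$. From $[M,S_j]=[S_j,M]=\delta_{ij}$ we get $P\cong e_iA\oplus P'$. The cokernel of $\Hom_A(P,M)\to\Hom_A(P',M)$ thus has dimension $\dim\End_A(M)-\dim Me_i=0$. Proposition~\ref{prop air}\,\eqref{air1} gives $P'=0$. So $M\cong e_iA$, and $A$ is weakly symmetric.

Now $(-)^*$ is exact, so exactness of \eqref{eqn cotangent} at $C_1$ implies exactness at $C_2$. Tensoring with $S_i$ gives an exact sequence
\[
0\longrightarrow S'\longrightarrow e_iA\longrightarrow S_i\otimes_AC_2\longrightarrow S_i\otimes_AC_1\longrightarrow e_iA\longrightarrow S_i\longrightarrow0.
\]
The two middle terms are isomorphic because $Q$ is symmetric. So $S'$ has the dimension vector of $S_i$, and $S'\cong S_i$.
\end{proof}

Let $\mathfrak m$ be the arrow ideal of $\widehat{kQ}$, so that $\mathfrak m^n\subseteq\bar I$. Deleting all cycles of length greater than $n+1$ from $W$ changes the $\partial_aW$ by elements of $\mathfrak m\bar I$. By Nakayama's lemma it does not change $\bar I$. From now on we assume that $W$ is a finite sum.

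\begin{prop}\label{prop flat}
Let $R=\kX$ and $\widetilde W=W+\sum_pt_p\,p$, where $p$ runs over finitely many cycles of positive length and $t_p\in XR$. Let $F$ be the completed path algebra of $Q$ over $R$, and let $I$ be the closure of the ideal generated by the $\partial_a\widetilde W$ in the $(X,Q_1)$-adic topology. Then $\Gamma=F/I$ is a lift of $A$.
\end{prop}
\begin{proof}
We work with pseudocompact modules. The image of $I$ in $\widehat{kQ}$ is $\bar I$, so $\Gamma/X\Gamma=A$. By Nakayama's lemma $\Gamma$ is spanned over $R$ by finitely many paths. We need to show that $T=\{\gamma\in\Gamma\mid X\gamma=0\}$ vanishes.

Multiplication by $X$ identifies $T$ with $(I\cap XF)/XI$, so there is an exact sequence
\[
0\longrightarrow T\longrightarrow I/XI\longrightarrow\bar I\longrightarrow0
\]
of right $\widehat{kQ}$-modules. It splits, because $\widehat{kQ}$ is hereditary. Since $T\bar I=0$, the completed tensor product with $A$ is an exact sequence
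\[
0\longrightarrow T\longrightarrow I/\overline{XI+I^2}\xrightarrow{\ \varphi\ }\bar I/\overline{\bar I^2}\longrightarrow0.
\]
The middle term is an $A$-bimodule generated by the $\partial_a\widetilde W$. These satisfy $\sum_a[a,\partial_a\widetilde W]=0$, as is the case for any potential. The middle term is therefore a quotient of $\Coker(d_3)$. The composition
\[
\Coker(d_3)\twoheadrightarrow I/\overline{XI+I^2}\xrightarrow{\ \varphi\ }\bar I/\overline{\bar I^2}\longrightarrow C_1,
\]
whose last map is given by the universal derivation, is induced by $d_2$. It is injective by Proposition~\ref{prop jacobi period}. Hence $\varphi$ is injective and $T=0$.
\end{proof}

\begin{prop}\label{prop morse}
Assume $\operatorname{char}(k)=0$. In Proposition~\ref{prop flat} let $p$ run over all cycles of positive length at most $24n^2$, and let the $t_p$ be algebraically independent over $k$. Then the lift $\Gamma$ is separable.
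\end{prop}
\begin{proof}
The algebra $\bar K\otimes_R\Gamma$ is an $n$-dimensional quotient of $J=\bar KQ/(\partial_a\widetilde W\mid a\in Q_1)$. It suffices to show that $\Ext_J^1(V,V')=0$ for all simple $J$-modules $V,V'$ of dimension at most $n$.

We regard a representation of $Q$ over $\bar K$, with a fixed dimension vector, as a point $\rho$ of an affine space of matrices. A tangent vector $\xi$ at $\rho$ extends to a derivation from $\bar KQ$ to matrices, taken with respect to $\rho$ and vanishing on the $e_i$. For $f\in\bar KQ$ put $\Phi_f(\rho)=\Tr\rho(f)$, and write $\Phi=\Phi_{\widetilde W}$. Then $d\Phi(\xi)=\sum_a\Tr(\xi(a)\rho(\partial_a\widetilde W))$. So the $J$-modules are the critical points of $\Phi$. At such a point the kernel of the Hessian $H$ consists of the derivations which factor through $J$. Modulo inner derivations these form the space of self-extensions of $\rho$.

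Call $f$ \emph{short} if it is a combination of paths of length at most $12n^2$. Suppose that $\rho$ has dimension at most $2n$, and let $\xi,\xi'$ be tangent vectors. Then $f\mapsto\rho(f)+\varepsilon\xi(f)+\varepsilon'\xi'(f)$, with $(\varepsilon,\varepsilon')^2=0$, is a homomorphism into an algebra of dimension at most $12n^2$. Hence each value of $(\rho,\xi,\xi')$ is taken on a short element.

Let $f$ be short, or a product of two short elements. As the $t_p$ are algebraically independent and the characteristic is zero, there is a $k$-derivation $\delta$ of the field $\bar K$ which sends each $t_p$ to the coefficient of $p$ in $f$. Applying $\delta$ to the coefficients of the polynomial $\Phi$ gives $\Phi_f$, up to an additive constant. If $\rho$ is a critical point, then applying $\delta$ to the equations $d\Phi=0$ at $\rho$ therefore gives
\begin{equation}\label{eqn sard}
H(\delta\rho,\eta)+\Tr\eta(f)=0\qquad\text{for all tangent vectors }\eta.
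\end{equation}
Here $\delta\rho$ is the tangent vector obtained by applying $\delta$ to the entries of $\rho$.

First let $\rho$ afford $V$, so that $\rho$ maps onto the full matrix algebra. Assume that $\xi\in\Ker H$ is not inner. Then $\xi(\Ker\rho)$ is a non-zero ideal of the matrix algebra, so $\Tr\xi(f)\neq0$ for some short $f$. This contradicts \eqref{eqn sard} with $\eta=\xi$. Hence $\Ext^1_J(V,V)=0$.

Now let $V\not\cong V'$, and let $\rho$ afford $V\oplus V'$ in block diagonal form. Split the tangent space into blocks $T_{11}$, $T_{12}$, $T_{21}$ and $T_{22}$. Invariance of $\Phi$ under rescaling $V$ shows that $H$ pairs $T_{12}$ only with $T_{21}$, and vice versa. These two spaces have equal dimension because $Q$ is symmetric, and hence so do their intersections with $\Ker H$. In each of them the inner derivations form a subspace of dimension $\sum_i\dim Ve_i\cdot\dim V'e_i$. So if $\Ext^1_J(V,V')\neq0$, then there are non-inner $\xi\in T_{12}$ and $\xi'\in T_{21}$ in $\Ker H$.

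The image of $\rho$ is a product of two matrix algebras, and the off-diagonal blocks are simple bimodules over it. Thus $\xi$ and $\xi'$ map $\Ker\rho$ onto these blocks, and there are $u,v\in\Ker\rho$ with $\Tr(\xi(u)\xi'(v))\neq0$. Multiplying $u$ on the left by a preimage of the projection onto $V$, we may assume $\xi'(u)=0$. We may also assume that $u$ and $v$ are short. Put $f=uv$. Then
\[
d^2\Phi_f(\xi,\xi')=\Tr\big(\xi(u)\xi'(v)+\xi'(u)\xi(v)\big)\neq0.
\]
On the other hand $\eta(f)=0$ for all $\eta$, so $\delta\rho\in\Ker H$ by \eqref{eqn sard}. Since $\delta\rho\in T_{11}\oplus T_{22}$, the first case shows that it is inner, say $\delta\rho=[g,\rho]$ with $g$ commuting with the $e_i$. Applying $\delta$ to the equation $H(\xi,\xi')=0$ gives
\[
H(\delta\xi,\xi')+H(\xi,\delta\xi')+d^3\Phi([g,\rho],\xi,\xi')+d^2\Phi_f(\xi,\xi')=0.
\]
By invariance of $\Phi$ under conjugation, the third term equals $-H([g,\xi],\xi')-H(\xi,[g,\xi'])$. As $\xi,\xi'\in\Ker H$, the first three terms vanish. This is a contradiction.
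\end{proof}

The field $k(\!(X)\!)$ has infinite transcendence degree over $k$, so the required $t_p$ exist. Propositions~\ref{prop jacobi period}, \ref{prop flat} and \ref{prop morse}, together with Theorem~\ref{thmB} and \eqref{eqn wedderburn}, therefore prove Theorem~\ref{thmC}.

\begin{proof}[Proof of Theorem~\ref{thmA}]
The contraction algebra of a flopping contraction of a smooth threefold is finite-dimensional \cite{DW,Wemyss}. It is the completed Jacobi algebra of a potential \cite{VdB} on a symmetric quiver \cite{Wemyss} (see also \cite{Davison}). So the first assertion is a case of Theorem~\ref{thmC}. For an irreducible curve Hua and Toda \cite{HT} construct a flat deformation to $\prod_jM_j(\C)^{n_j}$, which gives the second.
\end{proof}

\section{Silting complexes and hyperplane arrangements}\label{sec silting}

We pair $K_0(\proj A)\otimes_\Z\mathbb R$ with dimension vectors by $\langle[e_iA],\beta\rangle=\beta_i$. The \emph{cone} of a basic two-term silting complex $\bar T=\bar T_1\oplus\cdots\oplus\bar T_r$ is the set of combinations of the $[\bar T_j]$ with positive coefficients. An algebra is \emph{silting-discrete} if all intervals in its poset of basic silting complexes are finite.

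Let $\mathcal C$ be the class of basic weakly symmetric algebras of period four which have a separable lift. To prove Theorem~\ref{thmD} we may assume that $A\in\mathcal C$ is connected and different from $k$. Fix a lift $\Gamma$ with $K\Gamma$ split semisimple.

\begin{lemma}\label{lemma mutation}
Let $\bar T$ be a basic two-term silting complex over $A$. Then $\bar T$ is tilting, and $B=\End(\bar T)$ lies in $\mathcal C$. For each row $\beta$ of the decomposition matrix of $A$, the non-zero numbers among the $\langle[\bar T_j],\beta\rangle$ have the same sign. The rows of the decomposition matrix of $B$ are the vectors $(|\langle[\bar T_j],\beta\rangle|)_j$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop air}\,\eqref{air2}, a Morita auto-equivalence which fixes each $e_iA$ also fixes each $\bar T_j$ up to isomorphism. This applies to the Nakayama functor. Serre duality then shows that $\bar T$ is tilting, and that $\Hom(\bar T,\bar T_j)\cong\Hom(\bar T_j,\bar T)^\vee$. So $B$ is weakly symmetric.

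It also applies to $-\otimes_A\bar\Omega$, by Lemma~\ref{lemma period}. The $j$-th simple $B$-module corresponds to an object $L_j\in\mathcal D^b(A)$. This object is characterised by $\Hom(\bar T_l,L_j[i])$ being $k$ for $(l,i)=(j,0)$ and zero otherwise. Hence $L_j\otimes_A\bar\Omega\cong L_j$. In the stable category $\mathcal D^b(A)/\mathcal K^b(\proj A)$, tensoring with $\bar\Omega$ sends each object to its fourth syzygy. Since the stable categories of $A$ and $B$ are equivalent, $B$ has period four.

Lift $\bar T$ to a tilting complex $T=\bigoplus_jT_j$ over $\Gamma$, using Proposition~\ref{prop lift silting}. Then $\End(T)$ is a lift of $B$, and $K\otimes_RT$ is a tilting complex over the semisimple algebra $K\Gamma$. So each simple $K\Gamma$-module $V$ occurs in the cohomology of $K\otimes_RT$ in exactly one degree $i_V$, and $K\otimes_R\End(T)$ is split semisimple. Thus $B\in\mathcal C$. The simple $K\otimes_R\End(T)$-module belonging to $V$ is $\Hom(K\otimes_RT,V[-i_V])$. If $V$ has dimension vector $\beta$, then this module has dimension vector $((-1)^{i_V}\langle[\bar T_j],\beta\rangle)_j$. The remaining claims follow.
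\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
By Lemma~\ref{lemma mutation} and Proposition~\ref{prop air}\,\eqref{air3}, the cone of $\bar T$ is open and meets none of the hyperplanes $\beta^\perp$. By Corollary~\ref{cor simple roots} every unit vector is a row of the decomposition matrix of $B$. This says that every facet of the cone lies in one of the $\beta^\perp$. So the cone is a chamber.

The cone determines the classes $[\bar T_j]$, which are the primitive vectors on its extremal rays. Hence it determines $\bar T$. In particular the two completions of $\bigoplus_{l\neq j}\bar T_l$ give the two chambers on either side of the corresponding wall. Any two chambers are joined by a sequence of wall crossings, so all chambers occur.

It follows that every algebra in $\mathcal C$ has only finitely many basic two-term silting complexes. By Lemma~\ref{lemma mutation} and induction, each complex obtained from $A$ by iterated irreducible left mutation is tilting, with endomorphism algebra in $\mathcal C$. By \cite[Theorem 2.4]{AM}, finiteness of the set of two-term silting complexes relative to each such complex implies that $A$ is silting-discrete.
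\end{proof}

\begin{remark}
If $\Gamma$ is a $\kX$-order, then by \cite[Corollary 6.5]{Eisele} the silting poset of its reduction is unchanged when $\Gamma$ is made into a $\kX$-order in another way. Taking $\Gamma$ as in Proposition~\ref{prop morse}, we see that $\Gamma/z\Gamma$ is silting-discrete for every central non-zero-divisor $z\in\rad(\Gamma)$, although these algebras need not be periodic.
\end{remark}

\end{document}
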